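\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\ii}{\mathrm i}
\newcommand{\eu}{\mathrm e}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The spin Benjamin--Ono equation]{Optimal well-posedness and soliton resolution for the spin Benjamin--Ono equation}
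\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spin Benjamin--Ono equation is an integrable system for Hermitian matrices that combines the Benjamin--Ono equation with the nonlinearity of half-wave maps. It was known to be globally well-posed in $H^k$ for integers $k\ge2$. We prove global well-posedness in $H^s$ for every $s>-1/2$, on the line and on the circle. The exponent $-1/2$ cannot be lowered. On the circle, we show that for Grassmannian-valued data the zero-dispersion limit is strong and equals the half-wave maps flow. On the line, we show that every $L^2$ solution resolves into polarized solitons and radiation, with no smallness, decay or spectral hypothesis.

The main tool is a version, for unbounded Lax operators, of the isometry criterion that Tang and Tian introduced for half-wave maps. The radiation is found by trace class scattering theory. It is a free wave multiplied by the path-ordered exponential of the initial datum.
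\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the Cauchy problem for the spin Benjamin--Ono equation
\begin{equation}\label{sBO}\tag{sBO}
\partial_tU=\partial_x\big(|D|U-U^2\big)-\ii[U,|D|U],\qquad U(0)=U_0.
\end{equation}
The unknown $U(t,x)$ is a Hermitian $d\times d$ matrix, $D=-\ii\partial_x$, and $x$ lies in $\X=\R$ or $\X=\T=\R/2\pi\mathbb Z$. Berntson, Langmann and Lenells \cite{BLL} introduced the equation and constructed multi-solitons from the spin Calogero--Moser system. It links two well-studied models. For $d=1$ it is the Benjamin--Ono (BO) equation. If the dispersive term is dropped and $U^2=\id$, it becomes, after a change of time scale, the half-wave maps equation
\begin{equation}\label{HWM}\tag{HWM}
\partial_t\mathbf U=-\tfrac{\ii}{2}[\mathbf U,|D|\mathbf U].
\end{equation}
The scaling $U\mapsto\mu U(\mu^2t,\mu x)$ singles out the regularity $s=-1/2$. On the line there are solitons of every positive speed and every polarization:
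\begin{equation}\label{soliton}
\rho_p(x-ct)\,ee^*,\qquad \rho_p(x)=\frac{2\im p}{|x+p|^2},\qquad c=\frac1{\im p}>0,\qquad e\in\C^d,\ |e|=1.
\end{equation}

G\'erard \cite{G1} found a Lax pair for \eqref{sBO}. The Lax operator is $L_U=D-T_U$, where $T_U$ is the Toeplitz operator with symbol $U$ on the $\C^d$-valued Hardy space. The resulting conservation laws gave the following result.

\begin{proposition}[G\'erard \cite{G1}]\label{smooth}
For every integer $k\ge2$, equation \eqref{sBO} is globally well-posed for Hermitian data in $H^k(\X)$. In particular, a datum in $H^\infty=\bigcap_kH^k$ has a unique solution in $C(\R;H^\infty)$.
\end{proposition}

To our knowledge, this is still the best global result for $d\ge2$. It does not reach the energy space $H^{1/2}$, and the long-time behavior of general solutions has not been described. The link with \eqref{HWM} has also remained formal; see \cite{BLL} and the introduction of \cite{GL1}. We address these three questions.

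Much more is known for $d=1$. Tao's gauge transformation \cite{Tao} led to well-posedness in $L^2$ \cite{IK,Mol}. The full range $s>-1/2$ was reached by G\'erard, Kappeler and Topalov \cite{GKT} on the circle, using Birkhoff coordinates, and by Killip, Laurens and Vi\c san \cite{KLV} in both geometries, using commuting flows. G\'erard \cite{G2} discovered an explicit formula for the solution. With it, Gassot, G\'erard and Miller \cite{GGM} proved soliton resolution for smooth decaying data, and Gassot and G\'erard \cite{GG} treated a class of infinite-order multi-solitons. Badreddine, Killip and Vi\c san \cite{BKV} showed that solitons are the only coherent structures in $L^2$ solutions. They also pointed to possible singular continuous spectrum as an obstacle to describing the rest of the solution. Pan and Tian \cite{PT1,PT2} study soliton resolution in the spaces $H^s$, $s>-1/2$. All these works concern the scalar equation.

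For \eqref{HWM}, G\'erard and Lenzmann \cite{GL1,GL2} used explicit formulas to construct global solutions, and in \cite{GL2} they formulated a stability principle that prevents loss of norm in such formulas. On the line, Tang and Tian \cite{TT} observed that the contraction appearing in the explicit formula must be an isometry as soon as it intertwines the Lax operator with some self-adjoint operator. This turns weak limits of solutions into strong limits.

Our well-posedness proof rests on that observation. The criterion in \cite{TT} is stated for bounded operators, whereas $L_U$ is unbounded and, for $s<0$, is defined through its quadratic form. We prove a criterion that covers this case, replacing the semigroup argument of \cite{TT} by a Green formula. It shows that the unitary propagators of smooth solutions converge strongly when the data converge in $H^s$. The solution is the image of the datum under its propagator, so well-posedness follows.

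For soliton resolution, we extract the solitons as in \cite{GGM,GG,TT}, from weak limits along rays and equality of norms. The eigenvalues may now be multiple, but a matrix form of Wu's identity \cite{Wu} shows that solitons with a common speed have orthogonal polarizations. For the radiation we first exclude singular spectrum on $(0,\infty)$. We then use the fact that \eqref{sBO} is a zero curvature equation, which provides a non-abelian form $G(t,x)$ of Tao's gauge. This gauge intertwines $L_{U(t)}$ with $D$ up to a locally trace class error. We show that the associated wave operator at a large time $t$ is close to $G(t)$ on outgoing waves, and finally compute $G(t)$ by averaging.

We use the following conventions. On $\R$ we set $\widehat f(\xi)=\int\eu^{-\ii x\xi}f\,dx$. On $\T$, $\widehat f(n)$ is the Fourier coefficient and $\mathcal Mf=\widehat f(0)$. The projection onto nonnegative frequencies is $\Pi$, and $\Pi_-=\id-\Pi$. We write
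\[
\HH^\sigma=\Pi H^\sigma(\X;\C^d),\qquad \HH=\HH^0,\qquad T_Af=\Pi(Af),\qquad H_Af=\Pi_-(Af),\qquad Q=\Pi U.
\]
The symbol $\|\cdot\|$ is the $L^2$ norm, inner products are linear in the first argument, and $\mathfrak S_2$ is the Hilbert--Schmidt class. Matrices carry the Frobenius norm. Operators on $\HH$ act on matrix functions column by column. For a matrix function $F$ we put $F^\dagger f=\int F(x)^*f(x)\,dx\in\C^d$. Data and potentials are always Hermitian.

Our results fall into two parts. The first concerns the flow on bounded time intervals, with the notion of well-posedness used in \cite{KLV}.

\begin{definition}\label{def}
Equation \eqref{sBO} is \emph{globally well-posed in $H^s$} if, for each $T>0$, the solution map of Proposition \ref{smooth} extends from $H^\infty$ to a continuous map $H^s\to C([-T,T];H^s)$. The extension is necessarily unique.
\end{definition}

\begin{theorem}[\textbf{Global well-posedness in $H^s$}]\label{T1}
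Let $d\ge1$, $\X\in\{\R,\T\}$ and $s>-1/2$. Then \eqref{sBO} is globally well-posed in $H^s(\X)$, the flow maps form a group, and the following hold.
\begin{itemize}
\item[(i)] $\sup_{t\in\R}\|U(t)\|_{H^s}$ is bounded in terms of $s$, $d$ and $\|U_0\|_{H^s}$.
\item[(ii)] There are unitary operators $\Omega_t$ on $\HH$, bounded on $\HH^\sigma$ for $-1/2\le\sigma\le s+1$ uniformly in $t$, such that
\[
\Pi U(t)=\Omega_t\Pi U_0,\qquad L_{U(t)}=\Omega_tL_{U_0}\Omega_t^*.
\]
They are given by the explicit formula \eqref{EFR} on $\R$ and \eqref{EFT} on $\T$.
\item[(iii)] If $s\ge0$, then $\|U(t)\|$ is conserved and $U$ solves \eqref{sBO} in the sense of distributions.
\end{itemize}
\end{theorem}

\begin{remark}
If $u$ solves BO, then $u\,\id$ solves \eqref{sBO}. Hence, for every $d$, the theorem fails for $s<-1/2$ on $\R$ and for $s\le-1/2$ on $\T$; see \cite[Section 1]{KLV} and \cite{GKT}. We do not discuss $s=-1/2$ on $\R$.
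\end{remark}

\begin{theorem}[\textbf{The half-wave maps limit}]\label{T2}
Let $U_0\in H^{1/2}(\T)$ satisfy $U_0^2=\id$ and have constant trace. For $\eps>0$, let $U^\eps$ be the solution, obtained from Theorem \ref{T1} by rescaling, of
\[
\partial_tU^\eps=\partial_x\big(\eps|D|U^\eps-(U^\eps)^2\big)-\ii[U^\eps,|D|U^\eps],\qquad U^\eps(0)=U_0.
\]
Let $\mathbf U$ be the solution of \eqref{HWM} with datum $U_0$ constructed in \cite{GL2}. Then, for every $T>0$,
\[
\lim_{\eps\to0}\ \sup_{|t|\le T}\|U^\eps(t)-\mathbf U(2t)\|=0.
\]
\end{theorem}

The second part concerns long times on the line. For $U_0\in L^2(\R)$, let $G_0$ be the path-ordered exponential of $U_0$, that is, the unitary matrix function defined by
\[
\partial_xG_0=\ii U_0G_0,\qquad G_0(0)=\id.
\]

\begin{theorem}[\textbf{Soliton resolution}]\label{T3}
Let $s\ge0$ and $U_0\in H^s(\R)$. Let $(\lambda_j)_{1\le j\le\omega}$, with $0\le\omega\le\infty$, be the negative eigenvalues of $L_{U_0}$ in increasing order and with multiplicity, and put $c_j=-2\lambda_j$. There exist $p_j\in\C$ with $\im p_j=1/c_j$, unit vectors $e_j\in\C^d$, and matrix functions $g_\pm$ with columns in $\HH^s$ such that, with $w_\pm(t)=G_0\,\eu^{\ii tD^2}g_\pm$,
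\[
\lim_{N\to\infty}\limsup_{t\to\pm\infty}\Big\|U(t)-\sum_{j\le\min(N,\omega)}\rho_{p_j}(\cdot-c_jt)\,e_je_j^*-w_\pm(t)-w_\pm(t)^*\Big\|_{H^s}=0.
\]
The parameters $p_j,e_j$ are the same in both time directions. If $j\ne k$ and $c_j=c_k$, then $e_j\perp e_k$. Moreover,
\[
\|U_0\|^2=2\pi\sum_jc_j+2\|g_\pm\|^2.
\]
\end{theorem}

\begin{remark}
At most $d$ solitons share a speed. For $s>1/2$ the resolution also holds in $L^\infty$. When $\omega=\infty$ we do not claim that the full soliton series converges at a fixed time. We also do not treat the long-time problem for $s<0$.
\end{remark}

\begin{remark}
If $U_0\in L^1\cap L^2$, then $G_0$ has limits at $\pm\infty$. In that case $w_\pm$ may be replaced, in $L^2$, by the free wave $\eu^{\ii tD^2}G_0(\mp\infty)g_\pm$.
\end{remark}

Section \ref{S2} collects facts about the Lax operator and smooth solutions. Sections \ref{S3} and \ref{S4} prove Theorems \ref{T1} and \ref{T2}. Section \ref{S5} determines the spectrum of the Lax operator, Section \ref{S6} extracts the solitons, and Section \ref{S7} studies the wave operators. The proof of Theorem \ref{T3} is completed in Section \ref{S8}.

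\section{Preliminaries}\label{S2}
Set $\|f\|_{\sigma,\kappa}=\|(|D|+\kappa)^\sigma f\|$ for $\kappa\ge1$. As in \cite{Tal,KLV}, for $-1/2<r\le0$ we have
\begin{equation}\label{HS}
\big\|(D+\kappa)^{-1/2}T_U(D+\kappa)^{-1/2}\big\|_{\mathfrak S_2}\le C_r\,\kappa^{-r-1/2}\|U\|_{r,\kappa}.
\end{equation}
Indeed, the square of the left side is a multiple of the integral of $|\widehat U(\zeta)|^2$ against
\[
\int_0^\infty\frac{d\eta}{(\eta+\kappa)(\eta+|\zeta|+\kappa)}=\frac{\log(1+|\zeta|/\kappa)}{|\zeta|}\lesssim_r\kappa^{-1-2r}(|\zeta|+\kappa)^{2r}.
\]
The corresponding sums on $\T$ obey the same bound.

We call $\kappa$ \emph{admissible} for $U\in H^r$ if the right side of \eqref{HS} is at most $1/2$. This holds for all large $\kappa$, uniformly on bounded subsets of $H^r$. Thus $L=L_U$ is a self-adjoint operator with form domain $\HH^{1/2}$. It is bounded below, and on $\R$ its essential spectrum is $[0,\infty)$. We write $R_z=(L-z)^{-1}$. By \eqref{HS}, the map $U\mapsto R_z$ is norm continuous from $H^r$ to the operators from $\HH^{-1/2}$ to $\HH^{1/2}$.

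\begin{lemma}\label{norms}
Let $\kappa$ be admissible for $U$.
\begin{itemize}
\item[(i)] For $|\sigma|\le1/2$, the norms $\|(L+\kappa)^\sigma f\|$ and $\|f\|_{\sigma,\kappa}$ differ by at most a factor $\sqrt2$.
\item[(ii)] If $\sigma>1/2$ and $U\in H^{\sigma-1}$, then $\dom(L+\kappa)^\sigma=\HH^\sigma$. The norms are equivalent, with constants depending on $\sigma$, $\kappa$ and $\|U\|_{H^{\sigma-1}}$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $\frac12(D+\kappa)\le L+\kappa\le\frac32(D+\kappa)$, so (i) is the L\"owner--Heinz inequality. For $\sigma>1/2$ there is $\delta>0$ for which the Sobolev product estimate
\begin{equation}\label{prod}
\|Uf\|_{H^{\sigma-1}}\le C\|U\|_{H^{\sigma-1}}\|f\|_{H^{\sigma-\delta}}
\end{equation}
holds. By a Neumann series, $L+\kappa':\HH^\sigma\to\HH^{\sigma-1}$ is an isomorphism once $\kappa'\ge\kappa$ is large in terms of $\|U\|_{H^{\sigma-1}}$. Since $L+\kappa'$ and $L+\kappa$ are comparable, the statement for $\sigma$ follows from the one for $\sigma-1$.
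\end{proof}

On the line, let $X^*$ be the operator $\widehat f\mapsto\ii\widehat f'$ on the domain $\{f\in\HH:\widehat f\in H^1(0,\infty)\}$, and let $I_+f=\widehat f(0^+)$. The functional $I_+$ is continuous in the graph norm, and $X^*$ is the adjoint of its own restriction to $\ker I_+$. We have
\begin{equation}\label{green}
X^*f=xf+\frac{I_+f}{2\pi\ii},\qquad \la X^*f,g\ra-\la f,X^*g\ra=-\frac{\ii}{2\pi}\la I_+f,I_+g\ra.
\end{equation}
For $w$ in the upper half-plane $\C_+$ and $e\in\C^d$, put $k_{w,e}=\frac{\ii e}{2\pi(x-\bar w)}$. Then
\[
X^*k_{w,e}=\bar wk_{w,e},\qquad I_+k_{w,e}=e,\qquad \la f,k_{w,e}\ra=\la f(w),e\ra,
\]
where $f(w)$ is the holomorphic extension of $f$. These vectors span a dense subspace of $\HH$.

The next lemma is the matrix form of commutator identities from \cite{G2,KLV,BKV}.

\begin{lemma}\label{comm}
Let $U\in H^r(\R)$, $z\notin\sigma(L)$ and $m_z=R_zQ$. Then $R_z$ preserves $\dom X^*$, and for $g\in\dom X^*$,
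\begin{equation}\label{commR}
I_+R_zg=-\frac1z\big(I_+g+m_{\bar z}^\dagger g\big),\qquad X^*R_zg=R_zX^*g-\ii R_z^2g+\frac{\ii}{2\pi}\,m_z\,I_+R_zg.
\end{equation}
\end{lemma}
\begin{proof}
Suppose first that $U\in H^\infty$. An integration by parts on the Fourier side gives
\[
X^*T_Uf=T_UX^*f+\tfrac{\ii}{2\pi}QI_+f,\qquad I_+T_Uf=Q^\dagger f\qquad(f\in\dom X^*).
\]
So $T_U$ is bounded on $\dom X^*$, while $(D+\kappa)^{-1}$ has norm $O(1/\kappa)$ there. For large $\kappa$, the Neumann series shows that $f=R_{-\kappa}g$ and $Df$ lie in $\dom X^*$. We then have $I_+Lf=-Q^\dagger f$ and $[X^*,L]f=\ii f-\frac{\ii}{2\pi}QI_+f$, which is \eqref{commR} for $z=-\kappa$.

Insert the first formula of \eqref{commR} in the second. The right sides are then holomorphic on the connected set $\C\setminus\sigma(L)$. As the graph of $X^*$ is closed, \eqref{commR} extends to this set. The right sides are also continuous in $U\in H^r$, so the general case follows by approximation.
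\end{proof}

Let $\DD=\dom X^*\cap\dom L$. Since $\|m_{-\kappa}\|=O(\kappa^{-1/2})$ as $\kappa\to\infty$, formula \eqref{commR} gives
\begin{equation}\label{moll}
X^*\kappa R_{-\kappa}g=\kappa R_{-\kappa}X^*g+C_\kappa g,\qquad \|C_\kappa g\|\le o(1)\big(\|g\|+|I_+g|\big).
\end{equation}
Hence $\DD$ is a core for both $X^*$ and $L$. Moreover, $\kappa R_{-\kappa}f\to f$ in both graph norms when $f\in\DD$.

\begin{lemma}\label{dense}
For $t\in\R$ and $z\in\C_+$, the space $(X^*-2tL-z)\DD$ is dense in $\HH$.
\end{lemma}
\begin{proof}
Let $h$ be orthogonal to this space, and set $h_\kappa=\kappa R_{-\kappa}h$. Testing with $\kappa R_{-\kappa}g$ for $g\in\dom X^*$, we get
\[
\la X^*g,h_\kappa\ra-\la g,(2tL+\bar z)h_\kappa\ra+\la C_\kappa g,h\ra=0.
\]
When $I_+g=0$, the last two terms are $O(\|g\|)$. Therefore $h_\kappa\in\dom X^*$. Now take $g=h_\kappa$ and the imaginary part:
\[
\tfrac1{4\pi}|I_+h_\kappa|^2+\im z\,\|h_\kappa\|^2\le o(1)\big(\|h_\kappa\|+|I_+h_\kappa|\big).
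\]
So $h_\kappa\to0$, and $h=0$.
\end{proof}

Let $A_t$ be the closure of $X^*-2tL$ on $\DD$. We have $-4\pi\im\la A_tf,f\ra=|I_+f|^2$ on $\DD$. Hence $I_+$ extends continuously to $\dom A_t$, and by Lemma \ref{dense} the operator $A_t-z$ is invertible for $z\in\C_+$.

We turn to smooth solutions. Let $S_\eta f=\Pi(\eu^{-\ii\eta x}f)$, where $\eta\ge0$ on $\R$ and $\eta=1$ on $\T$. On $\R$ this is the semigroup $\eu^{-\ii\eta X^*}$. The next proposition is the matrix version of the formulas in \cite{G2}.

\begin{proposition}\label{prop}
Let $U$ be an $H^\infty$ solution, and put $L_t=L_{U(t)}$. There are unitary operators $\Omega_t$ with $Q(t)=\Omega_tQ(0)$ and $L_t\Omega_t=\Omega_tL_0$. On $\T$,
\begin{equation}\label{EFT}
\widehat{\Omega_tF}(n)=\mathcal M\big[(\eu^{\ii t(2L_0+1)}S_1)^nF\big],\qquad n\ge0.
\end{equation}
On $\R$, for $f\in\DD=\dom X^*\cap\dom L_0$,
\begin{equation}\label{rel}
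\Omega_tf\in\dom X^*,\qquad X^*\Omega_tf=\Omega_t(X^*-2tL_0)f,\qquad I_+\Omega_tf=I_+f.
\end{equation}
If $s>-1/2$ and $-1/2\le\sigma\le s+1$, then $\|U(t)\|_{H^s}$ and the norm of $\Omega_t$ on $\HH^\sigma$ are bounded in terms of $\|U_0\|_{H^s}$, uniformly in $t$.
\end{proposition}
\begin{proof}
Since $U_x=Q_x+Q_x^*$ and $\ii|D|U=Q_x-Q_x^*$, the equation reads
\begin{equation}\label{form}
\partial_tU=\partial_x|D|U-2UQ_x-2Q_x^*U.
\end{equation}
Let $B=\ii(T_{|D|U}-T_U^2)$. Using $[T_A,D]=\ii T_{A_x}$, we find
\[
[B,L_t]=-T_{\partial_x|D|U}+2T_UT_{Q_x}+2T_{Q_x^*}T_U=-T_{\partial_tU}=\partial_tL_t,
\]
which is the Lax equation of \cite{G1}. The operator $B$ is skew-adjoint and bounded on every $\HH^k$. Solve $\mathcal V'=B\mathcal V$ with $\mathcal V(0)=\id$, and set $\Omega_t=\mathcal V(t)\eu^{\ii tL_0^2}$. Then $L_t\Omega_t=\Omega_tL_0$, and $\Omega_t$ is the unitary propagator of
\[
P=B+\ii L_t^2=\ii D^2-2T_U\partial_x-2T_{Q_x^*}.
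\]
By \eqref{form} we have $\partial_tQ=PQ$, so $Q(t)=\Omega_tQ(0)$.

Next, $S_\eta D=(D+\eta)S_\eta$, and
\[
S_\eta T_Af=T_AS_\eta f+\Pi\big(A\eu^{-\ii\eta x}\mathbf 1_{[0,\eta)}(D)f\big).
\]
The last term vanishes for $A=Q_x^*$. Therefore, for smooth $f$,
\begin{equation}\label{SP}
S_\eta Pf=(P+2\ii\eta L_t+\ii\eta^2)S_\eta f-2\Pi\big(U\eu^{-\ii\eta x}\mathbf 1_{[0,\eta)}(D)f_x\big).
\end{equation}
On $\T$ the last term is zero, so $\Omega_t^*S_1\Omega_t=\eu^{\ii t(2L_0+1)}S_1$. Also $P$ annihilates constants, so $\mathcal M\Omega_t=\mathcal M$. This gives \eqref{EFT}.

On $\R$ the last term of \eqref{SP} has norm at most $C\eta^{3/2}\|U\|\|f\|$. By Duhamel's formula,
\[
\Omega_t^*S_\eta\Omega_t=\eu^{2\ii t\eta L_0}S_\eta+O(\eta^{3/2})
\]
in operator norm as $\eta\to0$. Differentiating at $\eta=0$ gives the first two claims in \eqref{rel}. Further, $(P-\ii D^2)f=-2\partial_x\Pi(Uf)+2Q_xf$, and the Fourier transform of this function is bounded by $C\xi\|U\|\|f\|$. Hence $\widehat{\Omega_tF}(\xi)=\eu^{\ii t\xi^2}\widehat F(\xi)+O(\xi\|F\|)$ for every $F\in\HH$, which gives the third claim.

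For the bounds, let $r=\min(s,0)$, and choose $\kappa$ so that the right side of \eqref{HS} is at most $1/8$ for $U_0$. The quantity $\|(L_t+\kappa)^rQ(t)\|$ is conserved. As long as $\kappa$ is admissible for $U(t)$, Lemma \ref{norms}(i) gives $\|U(t)\|_{r,\kappa}\le2\sqrt2\|U_0\|_{r,\kappa}$. By continuity, $\kappa$ is admissible for all $t$. Thus $\Omega_t$ is uniformly bounded on $\HH^\sigma$ for $|\sigma|\le1/2$.

If $1/2<\sigma\le s+1$ and $\Omega_t$ is uniformly bounded on $\HH^{\sigma-1}$, then $U(t)$ is bounded in $H^{\sigma-1}$. Lemma \ref{norms}(ii) then bounds $\Omega_t$ on $\HH^\sigma$. Finitely many such steps complete the proof.
\end{proof}

\section{Proof of Theorem \ref{T1}: Global well-posedness in $H^s$}\label{S3}
We begin with the unbounded version of the criterion of Tang and Tian \cite[Section 3]{TT}.

\begin{lemma}[Isometry criterion]\label{iso}
Let $U_0\in H^r(\R)$, $L_0=L_{U_0}$ and $t\in\R$. Let $\Omega$ be a bounded operator on $\HH$ that satisfies \eqref{rel} in place of $\Omega_t$. Then
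\begin{equation}\label{EFR}
(\Omega F)(z)=\frac1{2\pi\ii}I_+(A_t-z)^{-1}F,\qquad F\in\HH,\ z\in\C_+.
\end{equation}
Suppose in addition that $\Omega(L_0+\kappa)^{-1}=\widetilde R\,\Omega$ for an admissible $\kappa$ and a bounded self-adjoint operator $\widetilde R$. Then $\Omega^*\Omega=\id$.
\end{lemma}
\begin{proof}
By \eqref{green}, $[(X^*-z)g](z)=I_+g/2\pi\ii$ for $g\in\dom X^*$. Taking $g=\Omega f$ gives
\begin{equation}\label{EFweak}
[\Omega(X^*-2tL_0-z)f](z)=\frac{I_+f}{2\pi\ii},\qquad f\in\DD.
\end{equation}
With Lemma \ref{dense}, this proves \eqref{EFR}.

Let $N=\id-\Omega^*\Omega$. The intertwining relation and its adjoint show that $N$ commutes with $(L_0+\kappa)^{-1}$, and hence with $L_0$. For $f,g\in\DD$, apply the Green formula \eqref{green} to the pair $(f,g)$ and to the pair $(\Omega f,\Omega g)$. The boundary terms coincide by \eqref{rel}. Subtracting gives $\la NA_tf,g\ra=\la Nf,A_tg\ra$. The terms containing $L_0$ cancel, so
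\[
\la NX^*f,g\ra=\la Nf,X^*g\ra.
\]
This identity extends to $f,g\in\dom X^*$, because $\DD$ is a core. For $f=k_{w,e}$ and $g=k_{w',e'}$ it reads $(\bar w-w')\la Nf,g\ra=0$. Since $\bar w\ne w'$, we conclude that $N=0$.
\end{proof}

\begin{proposition}\label{conv}
Let $U_{0,n}\in H^\infty$ converge to $U_0$ in $H^s$, where $s>-1/2$, and let $t_n\to t$. Then the corresponding operators $\Omega^n_{t_n}$ converge strongly on $\HH$. The limit $\Omega_t$ depends only on $U_0$ and $t$. It satisfies \eqref{EFT} on $\T$, and \eqref{rel} and \eqref{EFR} on $\R$.
\end{proposition}
\begin{proof}
Write $\Omega^n=\Omega^n_{t_n}$ and $r=\min(s,0)$. On $\T$, the operators $L_{U_{0,n}}$ converge in the norm resolvent sense. So \eqref{EFT} shows that $\Omega^n$ converges weakly. These operators are uniformly bounded on $\HH^{1/2}$, which embeds compactly in $\HH$. The convergence is therefore strong.

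On $\R$, any subsequence has a further subsequence along which $\Omega^n\to\Omega$ weakly and $U_n(t_n)\rightharpoonup\widetilde U$ in $H^r$. Let $\kappa$ be large, let $g\in\dom X^*$, and put
\[
f_n=(L_{U_{0,n}}+\kappa)^{-1}g,\qquad f=(L_0+\kappa)^{-1}g.
\]
Then $f_n\to f$ and $L_{U_{0,n}}f_n\to L_0f$. Also $X^*f_n\to X^*f$, by \eqref{commR}. The graph of $X^*$ is weakly closed, so \eqref{rel} passes to the limit for such $f$. By \eqref{moll}, it then holds for all $f\in\DD$. Thus $\Omega$ is given by \eqref{EFR}, and does not depend on the subsequence.

Let $\widetilde R_n=(L_{U_n(t_n)}+\kappa)^{-1}$ and $\widetilde R=(L_{\widetilde U}+\kappa)^{-1}$. Then
\[
\widetilde R_n-\widetilde R=\widetilde R_nT_{U_n(t_n)-\widetilde U}\widetilde R.
\]
For fixed $h\in\HH^{1/2}$, the map $V\mapsto T_Vh$ is compact from $H^r$ to $\HH^{-1/2}$. This is Rellich's theorem when $h$ is a Schwartz function, and it follows for general $h$ from \eqref{HS}. Hence $\widetilde R_n\to\widetilde R$ strongly. Passing to the weak limit in $\Omega^n(L_{U_{0,n}}+\kappa)^{-1}=\widetilde R_n\Omega^n$, we obtain $\Omega(L_0+\kappa)^{-1}=\widetilde R\,\Omega$. By Lemma \ref{iso}, $\Omega$ is an isometry. Isometries that converge weakly to an isometry converge strongly.
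\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The operators $\Omega^n_{t_n}$ are uniformly bounded on $\HH^s$ and on $\HH^{s+1}$. By Proposition \ref{conv}, interpolation and density, they converge strongly on $\HH^s$. Therefore
\[
\Pi U_n(t_n)=\Omega_{t_n}^n\Pi U_{0,n}\longrightarrow\Omega_t\Pi U_0\quad\text{in }H^s.
\]
A Hermitian function is determined by its image under $\Pi$. So $U_n(t_n)\to U(t)$ in $H^s$, where $U(t)$ depends only on $U_0$ and $t$. Since $t_n\to t$ is arbitrary, $U$ is continuous and $U_n\to U$ in $C([-T,T];H^s)$ for each $T$. Continuity of $U_0\mapsto U$ follows by a diagonal choice of smooth approximations. The group law and the uniform bounds pass to the limit.

The adjoint $(\Omega_t^n)^*$ is the propagator for the datum $U_n(t)$ over time $-t$. By Proposition \ref{conv} it also converges strongly, so $\Omega_t$ is unitary. The intertwining relation passes to the limit through the resolvents. This proves (i) and (ii).

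Let $s\ge0$. Then $\|Q(t)\|$ is conserved, as is the mean on $\T$, and hence so is $\|U(t)\|$. The nonlinearity in \eqref{form} can be written as
\[
UQ_x+Q_x^*U=\partial_x(Q^*Q)+(U-Q^*)Q_x+Q_x^*(U-Q).
\]
In each of the last two products, both factors have frequencies in the same half-line. The Fourier transforms of these products are thus bounded by $C|\xi|\|U\|^2$, and the corresponding bilinear bounds hold. So the nonlinearity is continuous from $L^2$ to the distributions, which proves (iii).
\end{proof}

\section{Proof of Theorem \ref{T2}: The half-wave maps limit}\label{S4}
G\'erard and Lenzmann \cite{GL2} show that $\mathbf U\in C(\R;H^{1/2}(\T))$, that $\mathbf U^2=\id$, and that
\[
\widehat{\mathbf U}(t,n)=\mathcal M\big[(\eu^{-\ii tT_{U_0}}S_1)^n\Pi U_0\big],\qquad n\ge0.
\]
We have $U^\eps(t)=\eps V(\eps t)$, where $V$ solves \eqref{sBO} with datum $U_0/\eps$. By \eqref{EFT},
\[
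\widehat{U^\eps}(t,n)=\mathcal M\big[(\eu^{\ii t(2\eps D-2T_{U_0}+\eps)}S_1)^n\Pi U_0\big],\qquad n\ge0.
\]
As $\eps\to0$, the generators converge to $-2T_{U_0}$ on $\HH^1$, which is a core for this bounded operator. The unitary groups therefore converge strongly, locally uniformly in $t$. It follows that $U^\eps(t_\eps)\rightharpoonup\mathbf U(2t)$ in $L^2$ whenever $t_\eps\to t$. Moreover,
\[
\|U^\eps(t_\eps)\|^2=\|U_0\|^2=2\pi d=\|\mathbf U(2t)\|^2.
\]
So the convergence is strong. As $t_\eps\to t$ is arbitrary, it is uniform on $[-T,T]$. \qed

\section{The spectrum of the Lax operator}\label{S5}
From now on $\X=\R$, $U_0\in L^2$, $Q_0=\Pi U_0$ and $L=L_{U_0}$. Then $\dom L=\HH^1$. We write $E$ for the spectral measure of $L$ and $\HH_\ac$ for its absolutely continuous subspace. For $d=1$, the next result goes back to Wu \cite{Wu}; see also \cite{BKV}.

\begin{proposition}\label{eig}
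One can choose orthonormal eigenfunctions $\varphi_j\in\DD$ for the eigenvalues $\lambda_j=-c_j/2$, points $p_j$ with $\im p_j=1/c_j$, and unit vectors $e_j$ such that
\[
I_+\varphi_j=\sqrt{4\pi/c_j}\;e_j,\qquad Q_0^\dagger\varphi_j=\sqrt{\pi c_j}\;e_j,\qquad (X^*+p_j)\varphi_j\perp\ker(L-\lambda_j).
\]
If $j\ne k$ and $\lambda_j=\lambda_k$, then $e_j\perp e_k$.
\end{proposition}
\begin{proof}
A negative eigenvalue $\lambda$ is isolated and has finite multiplicity. By Lemma \ref{comm}, its Riesz projection preserves the dense space $\dom X^*$. Hence $\ker(L-\lambda)\subset\DD$.

Let $\varphi,\psi\in\ker(L-\lambda)$. The first formula in \eqref{commR} gives $Q_0^\dagger\varphi=-\lambda I_+\varphi$. The second, paired with $\psi$, gives
\[
\la\varphi,\psi\ra=\frac1{2\pi}\la I_+\varphi,Q_0^\dagger\psi\ra=\frac{|\lambda|}{2\pi}\la I_+\varphi,I_+\psi\ra.
\]
By \eqref{green}, the compression of $X^*+\ii/(2|\lambda|)$ to $\ker(L-\lambda)$ is therefore self-adjoint. An orthonormal basis that diagonalizes it has all the stated properties.
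\end{proof}

We shall use Poltoratski's theorem \cite{Pol,JL}. For a finite measure $\mu$ on $\R$, write $\mathcal C\mu(z)=\int\frac{d\mu(\lambda)}{\lambda-z}$. If $\nu$ is finite and positive and $\beta\in L^1(\nu)$, the theorem says that
\[
\frac{\mathcal C(\beta\nu)(\lambda+\ii y)}{\mathcal C\nu(\lambda+\ii y)}\to\beta(\lambda)\quad\text{as }y\downarrow0,
\]
for almost every $\lambda$ with respect to the singular part $\nu_{\rm s}$. Recall also that $|\mathcal C\nu(\lambda+\ii y)|\to\infty$ for $\nu_{\rm s}$-almost every $\lambda$.

\begin{proposition}\label{spec}
We have $\HH_\ac=E((0,\infty))\HH$ and $E(\{0\})Q_0=0$. Consequently, with $Q_\ac=E((0,\infty))Q_0$,
\begin{equation}\label{decomp}
Q_0=\sum_j\sqrt{\pi c_j}\,\varphi_je_j^*+Q_\ac,\qquad \|Q_0\|^2=\pi\sum_jc_j+\|Q_\ac\|^2.
\end{equation}
\end{proposition}
\begin{proof}
Fix $k=k_{w,e}\ne0$ and let $\nu=\la E(\cdot)k,k\ra$. The $\C^d$-valued measure $Q_0^\dagger E(\cdot)k$ has the form $\beta\nu$ with $\beta\in L^1(\nu)$. Put
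\[
\gamma(z)=\mathcal C\nu(z)=\la R_zk,k\ra,\qquad a(z)=\mathcal C(\beta\nu)(z)=m_{\bar z}^\dagger k.
\]
Take $g=k$ in \eqref{commR}, pair with $k$, and use \eqref{green}. The result is
\begin{equation}\label{riccati}
\gamma'(z)+2\im w\;\gamma(z)=-\frac1{2\pi z}\big\la e+a(z),\,e+a(\bar z)\big\ra.
\end{equation}
Let $h=-1/\gamma$, which maps $\C_+$ into itself. Divide \eqref{riccati} by $\gamma^2$, and apply Poltoratski's theorem to the components of $\beta$ and $\bar\beta$. For $\nu_{\rm s}$-almost every $\lambda>0$ we find, as $y\downarrow0$,
\[
h(\lambda+\ii y)\to0,\qquad h'(\lambda+\ii y)\to-\frac{|\beta(\lambda)|^2}{2\pi\lambda}\le0.
\]
Thus $\im h(\lambda+\ii y)/y$ has a nonpositive limit. But by the Herglotz representation, this quotient is positive and does not decrease as $y\downarrow0$. Hence $\nu_{\rm s}((0,\infty))=0$.

Next multiply \eqref{riccati} by $z^3$ and let $z=\ii y\to0$. The left side tends to zero, and the right side tends to $-|Q_0^\dagger E(\{0\})k|^2/2\pi$. The vectors $k$ span a dense subspace, so both assertions follow. Formula \eqref{decomp} is then a consequence of Proposition \ref{eig}.
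\end{proof}

\section{Weak convergence and the solitons}\label{S6}
The argument of this section follows \cite[Section 4]{GGM} and \cite[Section 6]{TT}.

\begin{lemma}\label{rays}
The following hold as $t\to\pm\infty$.
\begin{itemize}
\item[(i)] If $F\perp\ker(L-\lambda)$, then $(\Omega_tF)(\cdot-2t\lambda)\rightharpoonup0$.
\item[(ii)] If $F\in\HH^1\cap\HH_\ac$, then $\|\Omega_tF\|_{L^\infty}\to0$.
\item[(iii)] For each $j$, $\displaystyle\Big\|\sqrt{\pi c_j}\,\Omega_t\varphi_j-\frac{\ii e_j}{x-c_jt+p_j}\Big\|\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix $z\in\C_+$, and note that $|(\Omega_tF)(y+z)|\le C_z\|F\|$ for $y\in\R$. By \eqref{EFweak}, for $f\in\DD$,
\begin{equation}\label{ray}
[\Omega_t(2tL+y)f](y+z)=[\Omega_t(X^*-z)f](y+z)-\frac{I_+f}{2\pi\ii}.
\end{equation}
The right side is bounded uniformly in $t$ and $y$. Let $|t_n|\to\infty$ and $-y_n/2t_n\to\lambda\in[-\infty,\infty]$. If $\lambda$ is finite, divide \eqref{ray} by $2t_n$. We get $(\Omega_{t_n}F)(y_n+z)\to0$ for $F$ in the closure of $(L-\lambda)\DD$, which is $\ker(L-\lambda)^\perp$. If $\lambda$ is infinite, divide by $y_n$. We get the same conclusion for all $F\in\HH$.

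This proves (i). It also shows that $\sup_y|(\Omega_tF)(y+z)|\to0$ for $F\in\HH_\ac$. Since $|f(y+\ii\delta)-f(y)|\le C\sqrt\delta\,\|f\|_{H^1}$ and $\Omega_t$ is uniformly bounded on $\HH^1$, (ii) follows.

For (iii), take $f=\varphi_j$ and $y=c_jt$ in \eqref{ray}. The left side vanishes. By (i) and Proposition \ref{eig},
\[
-(p_j+z)(\Omega_t\varphi_j)(c_jt+z)\to\frac{I_+\varphi_j}{2\pi\ii}.
\]
So $(\Omega_t\varphi_j)(\cdot+c_jt)$ converges weakly to $\ii e_j/(\sqrt{\pi c_j}(x+p_j))$. This function has norm one, so the convergence is strong.
\end{proof}

For each speed $c\in\{c_j\}$, put $\mathbf R_c=\sum_{c_j=c}\rho_{p_j}e_je_j^*$. Since $\rho_p=\frac{\ii}{x+p}-\frac{\ii}{x+\bar p}$, Lemma \ref{rays} and \eqref{decomp} give
\begin{equation}\label{weakc}
U(t,\cdot+ct)\rightharpoonup\mathbf R_c\quad\text{in }L^2\text{ as }t\to\pm\infty.
\end{equation}

\section{Wave operators}\label{S7}
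\begin{lemma}\label{gauge}
There is a continuous unitary matrix function $G(t,x)$ with $G(0)=G_0$ that satisfies, in the sense of distributions,
\begin{equation}\label{Geq}
\partial_xG=\ii UG,\qquad \partial_tG=\partial_x\big((Q-Q^*)G\big)-2\ii QUG.
\end{equation}
For each $t$, we have $G(t,x)-G_0(x)\to0$ as $|x|\to\infty$.
\end{lemma}
\begin{proof}
With $A=|D|U-U^2$, equation \eqref{sBO} reads $\partial_tU=\partial_xA-\ii[U,A]$. This is the compatibility condition for the system $\partial_xG=\ii UG$, $\partial_tG=\ii AG$. For smooth $U$ this system thus has a unitary solution with $G(0,0)=\id$. It is equivalent to \eqref{Geq}, because $\ii|D|U=Q_x-Q_x^*$.

For $L^2$ data, approximate by smooth solutions $U_n$. The first equation in \eqref{Geq} makes the $G_n$ uniformly H\"older continuous in $x$. The second makes $\phi*G_n$ uniformly Lipschitz in $t$, for each $\phi\in C_c^\infty$. So a subsequence converges locally uniformly, and \eqref{Geq} passes to the limit.

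Now let $\int\phi=1$. The second equation shows that $\phi*(G(t)-G_0)$ tends to zero at infinity. So do $G(t)-\phi*G(t)$ and $G_0-\phi*G_0$, because $\partial_xG(t)$ and $\partial_xG_0$ belong to $L^2$.
\end{proof}

For the moment fix $t$, and write $G=G(t)$, $U=U(t)$, $L_t=L_U$ and $J_t=T_G$. Since $(D-U)Gf=GDf$,
\begin{equation}\label{LJ}
(L_tJ_t-J_tD)f=\Pi(UH_Gf)=H_U^*H_Gf,\qquad f\in\HH^1.
\end{equation}
The operator $H_U(D+1)^{-1}$ is Hilbert--Schmidt. By Lemma \ref{norms}, so is $H_U\phi(L_t)$ for $\phi\in C_c^\infty(\R)$, with a norm bounded uniformly in $t$.

Given $a>0$, choose a smooth function $\chi$ equal to $1$ on $(-\infty,-a]$ and to $0$ on $[-a/2,\infty)$. Put $\mu(\xi)=\chi(\xi)/\xi$. If $\widehat f$ is supported in $[a,\infty)$, then
\begin{equation}\label{Gamma}
H_Gf=\Pi_-(\Gamma f),\qquad \Gamma=\chi(D)G=\mu(D)(UG)\in H^1.
\end{equation}
Hence $H_G\phi(D)$ is Hilbert--Schmidt for $\phi\in C_c^\infty((0,\infty))$. The same holds for $H_{G^*}\phi(D)$.

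We also need Rosenblum's inequality: for a Hilbert--Schmidt operator $K$,
\begin{equation}\label{Ros}
\int_\R\|K\eu^{-\ii\tau D}f\|^2\,d\tau\le\|K\|_{\mathfrak S_2}^2\|\widehat f\|_{L^\infty}^2.
\end{equation}
For $K$ of rank one this is Plancherel's theorem, and the general case follows by summation.

\begin{lemma}\label{wave}
The strong limit $W_t=\lim_{\tau\to+\infty}\eu^{\ii\tau L_t}J_t\eu^{-\ii\tau D}$ exists. It is unitary from $\HH$ onto the absolutely continuous subspace of $L_t$, and $L_tW_t=W_tD$. If $\widehat f$ is bounded and supported in a compact interval $I\subset(0,\infty)$, then
\begin{equation}\label{WJ}
\|W_tf-J_tf\|^2\le C\|\widehat f\|_{L^\infty}\Big(\int_0^\infty\|H_G\eu^{-\ii\tau D}f\|^2\,d\tau\Big)^{1/2},
\end{equation}
where $C$ depends only on $I$ and $\|U_0\|$.
\end{lemma}
\begin{proof}
We use Pearson's theorem \cite[Theorem XI.7]{RS}: if $A,A'$ are self-adjoint, $J$ is bounded and $AJ-JA'$ is trace class, then $\eu^{\ii\tau A}J\eu^{-\ii\tau A'}$ converges strongly on the absolutely continuous subspace of $A'$. Let $\phi\in C_c^\infty((0,\infty))$ be real. By \eqref{LJ}, the theorem applies to $\phi(L_t)J_t\phi(D)$ and to its adjoint.

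Also by \eqref{LJ}, the operator $(L_t-z)^{-1}J_t-J_t(D-z)^{-1}$ is compact. By the Stone--Weierstrass theorem, $\phi(L_t)J_t-J_t\phi(D)$ is compact. So is $\phi(L_t)-\phi(D)$. Compact operators tend to zero along absolutely continuous orbits, so the cutoffs may be removed. Thus $W_t$ exists, and $\eu^{\ii\tau D}J_t^*\eu^{-\ii\tau L_t}\to W_t^*$ strongly on the absolutely continuous subspace of $L_t$.

We have $\id-J_t^*J_t=H_G^*H_G$ and $\id-J_tJ_t^*=H_{G^*}^*H_{G^*}$. The operators $H_G\phi(D)$ and $H_{G^*}\phi(L_t)$ are compact. Hence both limits are isometric, which proves the first assertions.

Since $\|J_t\|\le1$, the left side of \eqref{WJ} is at most $2\,|\la(W_t-J_t)f,W_tf\ra|$. By \eqref{LJ},
\[
\la(W_t-J_t)f,W_tf\ra=\ii\int_0^\infty\la H_G\eu^{-\ii\tau D}f,\,H_U\phi(L_t)W_t\eu^{-\ii\tau D}f\ra\,d\tau,
\]
where $\phi=1$ on $I$. Now apply the Cauchy--Schwarz inequality and \eqref{Ros}.
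\end{proof}

\begin{lemma}\label{cov}
For all $t$, we have $\Omega_tW_0=W_t\eu^{\ii tD^2}$.
\end{lemma}
\begin{proof}
The operator $\Omega_t^\tau=\eu^{\ii\tau D}\Omega_t\eu^{-\ii\tau D}$ is the propagator for the datum $U_0(\cdot+\tau)$. For $f\in\DD$ we have $\|U_0(\cdot+\tau)f\|\to0$ as $\tau\to\infty$. By \eqref{EFweak} and Lemma \ref{dense}, $\Omega_t^\tau$ converges weakly to the propagator $\eu^{\ii tD^2}$ of the zero solution. All these operators are unitary, so the convergence is strong.

For $f\in\HH$, Lemma \ref{gauge} and $\partial_xG\in L^2$ give
\[
\eu^{\ii\tau D}J_t\eu^{-\ii\tau D}f=\Pi(G(t,\cdot+\tau)f)=G_0(\tau)f+o(1)\qquad(\tau\to\infty).
\]
The same holds for $J_0$. The vectors $G_0(\tau)f$ stay in a compact set, and constant matrices commute with $\eu^{\ii tD^2}$. Therefore
\[
\|\Omega_tJ_0\eu^{-\ii\tau D}f-J_t\eu^{-\ii\tau D}\eu^{\ii tD^2}f\|\to0.
\]
Apply $\eu^{\ii\tau L_t}$ and use $\eu^{\ii\tau L_t}\Omega_t=\Omega_t\eu^{\ii\tau L}$.
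\end{proof}

The next lemma says that a free wave at a large time no longer interacts with the solution when it is translated to the right.

\begin{lemma}\label{out}
If $\widehat g\in C_c^\infty((0,\infty);\C^d)$, then
\[
\lim_{t\to+\infty}\int_0^\infty\big\|H_{G(t)}\eu^{-\ii\tau D}\eu^{\ii tD^2}g\big\|^2\,d\tau=0.
\]
\end{lemma}
\begin{proof}
Let $\widehat g$ be supported in $[a,\infty)$, let $\Gamma$ be as in \eqref{Gamma}, and put $f_\tau=\eu^{-\ii\tau D}\eu^{\ii tD^2}g$. Fix $0<\eps<1$. Constants below do not depend on $\eps$, and all bounds hold for $t$ large in terms of $\eps$.

\emph{Step 1: decomposition of $U$.} Choose $F_0\in\HH^1\cap\HH_\ac$ with $\|F_0-Q_\ac\|\le\eps$. Then choose $F$ with $\widehat F\in C_c^\infty((0,\infty))$ and $\|F-F_0\|_{H^1}\le\eps$. Let $\psi=\Omega_tF$. By Lemma \ref{rays} and \eqref{decomp}, there is a finite set $\mathcal S$ of speeds such that
\[
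\Big\|U(t)-\sum_{c\in\mathcal S}\mathbf R_c(\cdot-ct)-\psi-\psi^*\Big\|\le C\eps,\qquad \|\psi\|_{L^\infty}\le C\eps.
\]
Since $I_+\psi=I_+F=0$, relation \eqref{rel} gives $(x+2tD)\psi=\Omega_tX^*F+2tT_{U(t)}\psi$. Hence
\begin{equation}\label{psi}
\|(x+2tD)\psi\|\le C\eps t.
\end{equation}

\emph{Step 2: the solitons and $\psi$ do not contribute to $\Gamma$.} For $c\in\mathcal S$ let
\[
\mathbf B_c=\id+\sum_{c_j=c}\Big(\frac{x+\bar p_j}{x+p_j}-1\Big)e_je_j^*.
\]
The vectors $e_j$ in this sum are orthonormal. So $\mathbf B_c$ is unitary, and $\mathbf R_c\mathbf B_c=D\mathbf B_c$ has only positive frequencies. By \eqref{weakc}, the first equation in \eqref{Geq} and the Arzel\`a--Ascoli theorem,
\[
G(t,\cdot+ct)G(t,ct)^*\to\mathbf B_c\,\mathbf B_c(0)^*
\]
locally uniformly. Dominated convergence gives $\|\Pi_-(\mathbf R_c(\cdot-ct)G(t))\|\to0$.

Since $\psi$ has positive frequencies, $\mu(D)(\psi G)=\mu(D)(\psi\,\chi(2D)G)$. This has norm at most $C\|\psi\|_{L^\infty}$, because $\chi(2D)G$ is bounded in $L^2$. Altogether,
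\[
\|\Gamma-\Gamma_1\|\le C\eps,\qquad \Gamma_1=\mu(D)(\psi^*G),\qquad \|\Gamma_1\|\le C.
\]
Moreover, $(x-2tD)(\psi^*G)=[(x+2tD)\psi]^*G-2t\psi^*UG$, and $[x,\mu(D)]$ is bounded. So \eqref{psi} yields
\[
\|(x-2tD)\Gamma_1\|\le C\eps t.
\]

\emph{Step 3: conclusion.} For all $A,f\in L^2$, Fubini's theorem gives
\begin{equation}\label{fub}
\int_\R\|A\,\eu^{-\ii\tau D}f\|^2\,d\tau\le\|A\|^2\|f\|^2.
\end{equation}
So $\Gamma-\Gamma_1$ contributes at most $C\eps^2$ to the integral in the lemma. For $\Gamma_1$ we use the identity
\[
(2tD-\tau)(\Gamma_1f_\tau)=-[(x-2tD)\Gamma_1]f_\tau+\Gamma_1\,\eu^{-\ii\tau D}\eu^{\ii tD^2}(xg).
\]
If $\tau>0$ and $\xi<-\delta<0$, then $|2t\xi-\tau|\ge2t\delta$. Hence, by \eqref{fub},
\[
\int_0^\infty\|\mathbf 1_{(-\infty,-\delta)}(D)(\Gamma_1f_\tau)\|^2\,d\tau\le C\eps^2\delta^{-2}.
\]
The operator $\mathbf 1_{[-\delta,0]}(D)\Gamma_1$ has Hilbert--Schmidt norm at most $C\sqrt\delta$. By \eqref{Ros}, the frequencies in $[-\delta,0]$ contribute at most $C\delta$. Take $\delta=\eps^{2/3}$ and let $\eps\to0$.
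\end{proof}

\begin{proposition}\label{self}
For every $g\in\HH$, we have $\|\Omega_tW_0g-G(t)\eu^{\ii tD^2}g\|\to0$ as $t\to+\infty$.
\end{proposition}
\begin{proof}
By density we may assume that $\widehat g\in C_c^\infty((0,\infty))$. Let $f=\eu^{\ii tD^2}g$. Lemma \ref{cov} gives $\Omega_tW_0g=W_tf$. Lemma \ref{out} and \eqref{WJ} give $\|W_tf-J_tf\|\to0$. Finally,
\[
\|G(t)f-J_tf\|^2=\|f\|^2-\|J_tf\|^2=\|W_tf\|^2-\|J_tf\|^2\to0.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{T3}: Soliton resolution}\label{S8}
It remains to replace $G(t)$ by $G_0$. For $t>0$, define the isometry
\[
\Sigma_tf(x)=\frac{\eu^{\ii\pi/4}}{\sqrt{4\pi t}}\,\eu^{-\ii x^2/4t}\,\widehat f\Big(-\frac x{2t}\Big).
\]
It is classical that $\|\eu^{\ii tD^2}f-\Sigma_tf\|\to0$ as $t\to+\infty$, for every $f\in L^2$.

Let $g=W_0^*Q_\ac$, a matrix function. The solitons move to the right. So \eqref{decomp}, Lemma \ref{rays}(iii) and Proposition \ref{self} imply
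\begin{equation}\label{left}
\|Q(t)-G(t)\Sigma_tg\|_{L^2(-\infty,0)}\to0\qquad(t\to+\infty).
\end{equation}
Since $\widehat g\,\widehat g^*$ is Hermitian and integrable, there is a unique unitary matrix function $\Theta$ on $(0,\infty)$ with
\begin{equation}\label{Theta}
\Theta'(\xi)=\frac{\ii}{2\pi\xi}\,\Theta(\xi)\,\widehat g(\xi)\widehat g(\xi)^*,\qquad \Theta(+\infty)=\id.
\end{equation}

\begin{lemma}\label{avg}
For $0<a<b$,
\[
\lim_{t\to+\infty}\int_a^b\big|G(t,-2t\xi)-G_0(-2t\xi)\Theta(\xi)\big|\,d\xi=0.
\]
\end{lemma}
\begin{proof}
Fix $0<\eps<1$. Choose $g_\eps$ with $\widehat g_\eps\in C_c^\infty((0,\infty))$ and $\|g-g_\eps\|\le\eps$. Define $\Theta_\eps$ by \eqref{Theta} with $g_\eps$ in place of $g$. Then $|\Theta-\Theta_\eps|\le C\eps$ on $[a,\infty)$. We work on the half-line $x<0$ at times $\tau\ge\tau_0$, where $\tau_0$ is large in terms of $\eps$. Only the constants written $C_\eps$ depend on $\eps$.

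Let $v=\Sigma_\tau g_\eps$. By \eqref{left},
\[
UG=GvG+v^*+O_{L^2}(\eps),\qquad QUG=GvGvG+Gvv^*+O_{L^1}(\eps).
\]
Each of $GvG$, $v^*$ and $GvGvG$ has the form $\eu^{\ii kx^2/4\tau}\alpha$, with $k=-1,1,-2$ respectively. The amplitude $\alpha$ is supported where $C_\eps^{-1}\le|x|/\tau\le C_\eps$. Write
\[
\eu^{\ii kx^2/4\tau}\alpha=\partial_xY+Z,\qquad Y=\eu^{\ii kx^2/4\tau}\frac{2\tau\alpha}{\ii kx},\qquad Z=-\eu^{\ii kx^2/4\tau}\partial_x\Big(\frac{2\tau\alpha}{\ii kx}\Big).
\]
Recall that $\|\partial_xG\|=\|U_0\|$. In the first two cases, $\|Y\|\le C_\eps$ and $\|Z\|\le C_\eps\tau^{-1/2}$. In the third, $\|Y\|+\|Z\|_{L^1}\le C_\eps\tau^{-1/2}$. Thus \eqref{Geq} becomes
\begin{align}
\partial_xG&=\partial_xY_1+Z_1,&&\|Y_1\|\le C_\eps,\quad\|Z_1\|\le C\eps,\label{e1}\\
\partial_\tau G&=-2\ii Gvv^*+\partial_xY_2+Z_2,&&\|Y_2\|\le C,\quad\|Z_2\|_{L^1}\le C\eps.\label{e2}
\end{align}

Let $\vartheta(\tau,x)=\Theta_\eps(-x/2\tau)$. By \eqref{Theta}, $\partial_\tau\vartheta=-2\ii\vartheta vv^*$ and $\|\partial_x\vartheta\|\le C_\eps\tau^{-1/2}$. By \eqref{e2}, the function $K=G\vartheta^*$ therefore satisfies
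\[
\partial_\tau K=\partial_x(Y_2\vartheta^*)+Z_3,\qquad \|Z_3\|_{L^1}\le C\eps.
\]
Put $I_t=[-2bt,-2at]$ and $\ell=\sqrt{t/\eps}$. Let $\phi_\ell=\ell^{-1}\phi(\cdot/\ell)$, where $\phi\in C_c^\infty((-1,1))$ is nonnegative with integral one. Integrating in time, we get for large $t$
\[
\|\phi_\ell*(K(t)-K(\tau_0))\|_{L^1(I_t)}\le Ct\big(\sqrt t/\ell+\eps\big)\le Ct\sqrt\eps.
\]

We now remove the convolution. By \eqref{e1} and the bound on $\partial_x\vartheta$,
\[
\|K(t,\cdot+y)-K(t)\|_{L^2(I_t)}\le C_\eps+C\eps\ell\qquad(|y|\le\ell).
\]
Hence $\|K(t)-\phi_\ell*K(t)\|_{L^1(I_t)}\le Ct\sqrt\eps+o(t)$. At the fixed time $\tau_0$, we have $K=G$ near $x=-\infty$, and so
\[
\|K(\tau_0)-\phi_\ell*K(\tau_0)\|_{L^1(I_t)}\le C\sqrt t\,\ell\,\|U(\tau_0)\|_{L^2(-\infty,-at)}=o(t).
\]
Lemma \ref{gauge} also gives $\|K(\tau_0)-G_0\|_{L^1(I_t)}=o(t)$. Altogether,
\[
\limsup_{t\to+\infty}\ t^{-1}\|G(t)-G_0\vartheta(t)\|_{L^1(I_t)}\le C\sqrt\eps.
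\]
The lemma follows on letting $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]Let $V=\Theta(D)W_0^*$. This operator is unitary from $\HH_\ac$ onto $\HH$, and $VL=DV$. By Lemma \ref{avg} and dominated convergence,
\[
\|G(t)\Sigma_tf-G_0\Sigma_t\Theta(D)f\|\to0,\qquad f\in\HH.
\]
Together with Proposition \ref{self}, this gives
\begin{equation}\label{rad}
\Omega_tF-G_0\eu^{\ii tD^2}VF\to0\quad\text{in }L^2\text{ as }t\to+\infty,\qquad F\in\HH_\ac.
\end{equation}

We upgrade this to $H^s$. Multiplication by $G_0$ is bounded on $H^\sigma$ for $0\le\sigma\le s+1$. For $\sigma\le1$ this follows from $D(G_0f)=U_0G_0f+G_0Df$ and interpolation. For larger $\sigma$ it follows from the same identity by induction, using \eqref{prod} with $\delta=1/4$. By Lemma \ref{norms} and Theorem \ref{T1}(ii), both operators in \eqref{rad} are uniformly bounded from $\HH_\ac\cap\HH^\sigma$ to $H^\sigma$, for $\sigma=s$ and $\sigma=s+1$. By spectral truncation, $\HH_\ac\cap\HH^{s+1}$ is dense in $\HH_\ac\cap\HH^s$. So \eqref{rad} holds in $H^s$ for $F\in\HH_\ac\cap\HH^s$.

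In the same way, Lemma \ref{rays}(iii) holds in $H^s$, because $\varphi_j\in\HH^{s+1}$. For the tail of \eqref{decomp}, Lemma \ref{norms} gives
\[
\sup_t\Big\|\Omega_t\sum_{j>N}\sqrt{\pi c_j}\,\varphi_je_j^*\Big\|_{H^s}^2\le C\sum_{j>N}c_j\to0\qquad(N\to\infty).
\]
Apply $\Omega_t$ to \eqref{decomp}, set $g_+=VQ_\ac$, and use $U=Q+Q^*$. This proves the expansion as $t\to+\infty$. The identity for $\|U_0\|^2=2\|Q_0\|^2$ follows from \eqref{decomp}, and the orthogonality of the polarizations from Proposition \ref{eig}.

Finally, $\widetilde U(t,x)=\overline{U(-t,-x)}$ also solves \eqref{sBO}. Conjugation by the antiunitary map $f\mapsto\overline{f(-\cdot)}$ turns $L$, $\Omega_{-t}$, $\eu^{-\ii tD^2}$ and $G_0$ into the corresponding objects for $\widetilde U$ at time $t$. Hence \eqref{rad} holds as $t\to-\infty$ with another unitary operator $V$, which defines $g_-$. Lemma \ref{rays}(iii) holds in both time directions with the same $p_j$ and $e_j$. This completes the proof.
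\end{proof}

\end{document}
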